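\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\numberwithin{equation}{section}
\newtheorem{Theorem}[equation]{Theorem}
\newtheorem{Proposition}[equation]{Proposition}\newtheorem{Lemma}[equation]{Lemma}
\newtheorem{Corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[equation]{Definition}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\oW}{\overline{\W}}
\newcommand{\oM}{\overline{\M}}
\DeclareMathOperator{\ad}{ad}

\begin{document}

\title{Singular monopoles and generalized affine Grassmannian slices}
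\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Bullimore, Dimofte, and Gaiotto predicted that monopoles on $\RR^3$ with Dirac singularities are classified by their scattering matrices, that is, by the points of the generalized affine Grassmannian slices $\W^\lambda_\mu$. We prove this for every compact connected gauge group, every mass, and any number of singular points. We also show that $\oW^\lambda_\mu$ is homeomorphic to the partial compactification of the moduli space by monopole bubbling. Thus the Coulomb branch of an ADE quiver gauge theory is a space of singular monopoles, and its symplectic leaves are the bubbling strata.
\end{abstract}

\maketitle

\section{Introduction}

Smooth monopoles on $\RR^3$ are classified by based rational maps from $\PP^1$ to a flag variety. This theorem is due to Donaldson \cite{D1} for $SU(2)$, to Hurtubise \cite{Hu} for the classical groups, and to Jarvis \cite{J1,J2} in general. The rational map is read off from scattering along a family of parallel lines, so the solutions of a nonlinear differential equation are described by a finite amount of algebraic data.

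Monopoles with Dirac singularities should be related in the same way to a much larger class of varieties. Hanany and Witten \cite{HW} argued that their moduli spaces are Coulomb branches of $3d$ $\mathcal N=4$ quiver gauge theories, and Bullimore, Dimofte, and Gaiotto \cite[\S 6.4]{BDG} proposed to describe them by scattering matrices. Braverman, Finkelberg, and Nakajima \cite{BFN} made this proposal into the definition of the \textbf{generalized affine Grassmannian slices} $\oW^\lambda_\mu$, and proved that in types ADE these varieties are the Coulomb branches. Muthiah and Weekes \cite{MW} then showed that the pieces of the decomposition
\begin{equation}\label{eq:strata}
\oW^\lambda_\mu=\bigsqcup_{\nu\text{ dominant},\ \mu\le\nu\le\lambda}\W^\nu_\mu
\end{equation}
are smooth, and hence are the symplectic leaves. They record two expectations from physics that lie behind their result. First, $\W^\lambda_\mu(\CC)$ should really be a moduli space of singular monopoles. Second, \eqref{eq:strata} should describe \textbf{monopole bubbling}, in which a smooth monopole falls into the singularity and lowers its charge. We prove both statements.

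Let $K$ be a compact connected Lie group with complexification $G$. Let $\M^\lambda_\mu(m)$ be the set of isomorphism classes of framed $K$-monopoles whose Higgs field behaves like $\lambda/2r$ at the origin and like $m+\mu/2r$ at infinity (Definition \ref{def:framed}). The mass $m$ is arbitrary. We choose the positive Weyl chamber so that it contains $m+\varepsilon\mu$ for all small $\varepsilon>0$, and we take $\lambda$ dominant.

\begin{Theorem}[Theorems \ref{thm:bijection} and \ref{thm:bubbling} in the main text]\label{thm:intro}
Scattering defines a bijection $\M^\lambda_\mu(m)\to\W^\lambda_\mu(\CC)$. These bijections combine into a homeomorphism
\[
\bigsqcup_{\nu\text{ \rm dominant},\ \nu\le\lambda}\M^\nu_\mu(m)\ \longrightarrow\ \oW^\lambda_\mu(\CC),
\]
where on the left convergence means smooth convergence away from the origin, with uniform decay at infinity. The analogous statements hold for any finite number of singular points.
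\end{Theorem}

Known properties of slices now become theorems about monopoles. By \cite{BFN,MW}, if $\mu\le\lambda$ then $\M^\lambda_\mu(m)$ is a connected manifold of real dimension $4\langle\lambda-\mu,\rho\rangle$, where $\rho$ is the half-sum of the positive roots. Every monopole of charge $\nu\le\lambda$ at the origin is a limit of monopoles of charge $\lambda$. In types ADE, \cite[Theorem 3.10]{BFN} identifies the partially compactified moduli space with a Coulomb branch. We also prove the criterion for the existence of singular monopoles conjectured by Moore, Royston, and Van den Bleeken \cite{MRV} (Corollary \ref{cor:exist}).

\subsection{Previously known cases}
Without singular points, the classification is the work of Donaldson, Hurtubise, and Jarvis cited above. For $m=0$ and one singular point, Kronheimer's correspondence \cite{Kr} turns monopoles into circle-invariant instantons on $\RR^4$. That case is essentially an equivariant form of Donaldson's description of instantons \cite{D2}; see \cite{BF} for the relation to ordinary slices. Singular monopoles of rank two were studied by twistor methods and the Nahm transform in \cite{Kr,CK}. In type A, the slices are Cherkis bow varieties \cite{NT}.

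Kapustin and Witten \cite{KW} introduced monopole bubbling and related Dirac singularities to Hecke modifications. Correspondences of this kind have been proved on the product of a Riemann surface with an interval \cite{No} or a circle \cite{CH}, and on $S^1\times\CC$ \cite{Mo}. We know of no earlier proof of either part of Theorem \ref{thm:intro} for a general group and nonzero mass when singular points are present.

\subsection{Our approach}
Following Hitchin \cite{Hi}, we solve the equation $(\nabla_t+\Phi)\sigma=0$ along vertical lines. This produces frames at $t=\pm\infty$, each ambiguous by a unipotent group. The matrix relating them is a double coset, and $\W_\mu$ is the set of normal forms for such cosets. This is the analytic counterpart of the product decomposition in \cite[\S 3.1]{MW}.

Conversely, the Gauss decomposition of a point of $\W_\mu$ gives an approximate solution with error $O(r^{-3})$. We correct it by solving Dirichlet problems on an exhaustion of $\RR^3$. This strategy comes from Donaldson \cite{D3} and Simpson \cite{Si}, and is close to that of Jarvis \cite{J2}.

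The approximate solutions degenerate near a singular point when bubbling occurs, so a different estimate is needed there. We construct subharmonic functions that depend only on a bound for the pole order of the scattering matrix. They give an estimate that is uniform across the strata of \eqref{eq:strata}.

\section{Preliminaries}

\subsection{Group theoretic data}
Let $T\subset G$ be the complexification of a maximal torus of $K$. Let $U^\pm$ be opposite maximal unipotent subgroups normalized by $T$, and let $P$ be the coweight lattice. We write $\mu\le\lambda$ if $\lambda-\mu$ is a sum of positive coroots. Fix a faithful unitary representation $V$ of $K$, and regard elements of $G$ as matrices.

Throughout, we fix $m\in P\otimes\RR\subset i\mathfrak k$ and $\mu\in P$ such that $m+\varepsilon\mu$ is dominant for all small $\varepsilon>0$. Let $L$ be the common centralizer of $m$ and $\mu$. Let $N^\pm\subset U^\pm$ be the unipotent radicals of the two parabolic subgroups $LU^\pm$. Thus $\mathfrak g=\fn^+\oplus\fl\oplus\fn^-$, and the roots $\alpha$ of $\fn^+$ are those with
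\begin{equation}\label{eq:roots}
\alpha(m)>0,\qquad\text{or}\qquad \alpha(m)=0\ \text{ and }\ \alpha(\mu)>0 .
\end{equation}

\subsection{Generalized affine Grassmannian slices}
We work with complex points. For an algebraic group $H$, let $H_1[[z^{-1}]]$ denote the subgroup of $H[[z^{-1}]]$ of series with constant term $1$. Following \cite[\S 2(xi)]{BFN}, put
\[
\W_\mu=U^+_1[[z^{-1}]]\,z^\mu\, T_1[[z^{-1}]]\,U_1^-[[z^{-1}]].
\]
The element $z^\mu$ is central in $L$, and $L_1[[z^{-1}]]$ has a Gauss decomposition. So $\W_\mu$ is also the set of products
\begin{equation}\label{eq:gauss}
S=u_+\,z^\mu h\,u_-,\qquad u_\pm\in N_1^\pm[[z^{-1}]],\quad h\in L_1[[z^{-1}]],
\end{equation}
and the factors are unique.

Fix finitely many distinct points $z_k\in\CC$ and a tuple $\lambda=(\lambda_k)$ of dominant coweights. Let $\W^\lambda_\mu$ be the set of $S\in G(\CC(z))$ such that
\begin{itemize}
\item $S$ is a regular map from $\CC\setminus\{z_k\}$ to $G$;
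\item $S\in G[[z-z_k]]\,(z-z_k)^{\lambda_k}\,G[[z-z_k]]$ for each $k$;
\item the expansion of $S$ at infinity lies in $\W_\mu$.
\end{itemize}
In the second condition the outer factors can be taken convergent, by approximating the left one to high order. Let $\oW^\lambda_\mu$ be the union of the $\W^\nu_\mu$ over tuples of dominant coweights with $\nu_k\le\lambda_k$. For a single point at $0$ these are the slices of \cite{BFN,MW}. For several points they are fibres of the Beilinson--Drinfeld deformation in \cite{BFN}.

There is an integer $q$ that bounds the pole orders of $S$ and $S^{-1}$, at each $z_k$ and at infinity, for all $S\in\oW^\lambda_\mu$. Hence convergence in $\oW^\lambda_\mu$ is the same as locally uniform convergence on $\CC\setminus\{z_k\}$, and also the same as uniform convergence on one large circle.

\begin{Lemma}\label{lem:factors}
For $S\in\oW^\lambda_\mu$, the factors $u_\pm,h$ are rational functions. If $S_n\to S$, then there is an $R_0$ such that the factors of all the $S_n$ are holomorphic on $R_0\le|z|\le\infty$ and converge uniformly there.
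\end{Lemma}

\begin{proof}
The factors are regular functions on the open cell $N^+LN^-$. This cell is the nonvanishing locus of a regular function $\Theta$ on $G$ such that $\Theta(n_+ln_-)$ is a character of $l$. For a fixed large $q'$, the function $\Theta(S_n)\prod(z-z_k)^{q'}$ is a monic polynomial of fixed degree. These polynomials converge, so their roots are bounded. The factors therefore converge on a circle enclosing all the roots and all the $z_k$. They converge outside it by the maximum principle.
\end{proof}

\subsection{The Bogomolny equation}
Write $\RR^3=\CC\times\RR$, with coordinates $(z,t)$, and let $r$ be the distance to the origin. A \textbf{monopole} consists of a principal $K$-bundle $E$, a connection $A$, and a section $\Phi$ of $i\ad E$ such that
\begin{equation}\label{eq:bog}
F_A=i*\nabla\Phi .
\end{equation}
On the associated $G$-bundle, put $D_t=\nabla_t+\Phi$ and $D_{\bar z}=\nabla_{\bar z}$. Two of the three components of \eqref{eq:bog} say that these operators commute. A $G$-bundle with such a commuting pair is called \textbf{mini-holomorphic} \cite{Mo}. A \textbf{holomorphic frame} is a local section annihilated by both operators. Locally, two holomorphic frames differ by a holomorphic function of $z$ alone.

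A \textbf{metric} on a $G$-bundle is a reduction to $K$. In a frame $\sigma$ it is a positive Hermitian matrix $H\in G$, and in the frame $\sigma g$ it is $g^*Hg$. A metric on a mini-holomorphic bundle determines a pair $(A,\Phi)$. In a holomorphic frame,
\[
A_{\bar z}=0,\qquad A_z=H^{-1}\partial_zH,\qquad A_t=-\Phi=\tfrac12H^{-1}\partial_tH.
\]
The remaining component of \eqref{eq:bog} is $\cE(H)=0$, where
\[
\cE(H)=4\,\partial_{\bar z}(H^{-1}\partial_zH)+\partial_t(H^{-1}\partial_tH).
\]
We then call $H$ a \textbf{solution}. The endomorphism $\cE(H)$ is self-adjoint for $H$, and $\|\cE(H)\|$ denotes its operator norm on $V$.

The \textbf{Dirac monopole} $(E^D,A^D,\Phi^D)$ of mass $m$ and charge $\mu$ has holomorphic frames $\sigma^D_\pm$, defined where $r\pm t>0$, with $\sigma^D_-=\sigma^D_+z^\mu$. Its metric in these frames is $d_\pm^2$, where
\[
d_\pm=e^{-mt}(r\pm t)^{\mp\mu/2}.
\]
This is a solution because $(r+t)(r-t)=|z|^2$ and $\log(r\pm t)$ is harmonic. The frames $e_\pm=\sigma^D_\pm d_\pm^{-1}$ are unitary. In the frame $e_+$ we have
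\begin{equation}\label{eq:dirac}
\Phi^D=m+\frac{\mu}{2r},\qquad A^D_t=0,\qquad A^D_{\bar z}=\frac\mu2\,\partial_{\bar z}\log(r+t).
\end{equation}

\subsection{Singularities and framings}
Consider the Hopf map $\CC^2\to\RR^3$ given by $z=\zeta_1\zeta_2$ and $t=\frac12(|\zeta_1|^2-|\zeta_2|^2)$. It satisfies $r+t=|\zeta_1|^2$ and $r-t=|\zeta_2|^2$. A mini-holomorphic bundle pulls back to a holomorphic bundle, and the chain rule gives
\begin{equation}\label{eq:hym}
\sum_{j=1}^2\partial_{\bar\zeta_j}(H^{-1}\partial_{\zeta_j}H)=\frac r2\,\cE(H).
\end{equation}
So solutions pull back to Hermitian Yang--Mills metrics.

A monopole has a \textbf{Dirac singularity} of charge $\nu$ at the origin if the following holds near that point. There are holomorphic frames $\tau_\pm$, defined where $r\pm t>0$, with $\tau_-=\tau_+z^\nu$, such that the matrix of the metric in the frame
\begin{equation}\label{eq:lift}
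\tau_+\zeta_1^{\nu}=\tau_-\zeta_2^{-\nu}
\end{equation}
extends smoothly over $0\in\CC^2$. This is Kronheimer's definition \cite{Kr}, written in an equivariant holomorphic trivialization; see \cite{CH,MY}.

Fix a finite set $\Sigma$ of points $p_k=(z_k,t_k)$. After a rotation of $\RR^3$ we may assume that the $z_k$ are distinct. Let $r_k$ be the distance to $p_k$, and put
\[
\ell_k^\pm=r_k\pm(t-t_k),\qquad M_\pm=\{\ell_k^\pm>0\text{ for all }k\}.
\]
Then $M_+\cup M_-=\RR^3\setminus\Sigma$ and $M_+\cap M_-=(\CC\setminus\{z_k\})\times\RR$.

\begin{Definition}\label{def:framed}
A \textbf{framed monopole} is a monopole on $\RR^3\setminus\Sigma$ with a Dirac singularity of charge $\lambda_k$ at each $p_k$, together with an identification $E\cong E^D$ outside a ball. We require that $\beta=(A-A^D,\Phi-\Phi^D)$ satisfy
\begin{equation}\label{eq:decay}
|\beta|\le Cr^{-1-\epsilon},\qquad|\nabla^j\beta|\le C_j\quad(j\ge1)
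\end{equation}
for some $\epsilon>0$. An isomorphism of framed monopoles is a gauge equivalence that tends to $1$ at infinity. We write $\M^\lambda_\mu(m)$ for the set of isomorphism classes, and $\oM^\lambda_\mu(m)$ for the union of the $\M^\nu_\mu(m)$ with $\nu_k\le\lambda_k$.
\end{Definition}

A sequence in $\oM^\lambda_\mu(m)$ \textbf{converges} if it has representatives with two properties. First, the framings are defined outside one fixed ball and satisfy \eqref{eq:decay} with fixed constants. Second, in suitable unitary trivializations over $M_\pm$, the transition functions, the framings, and the pairs $(A,\Phi)$ converge in $C^\infty_{\rm loc}$ to those of an element of $\oM^\lambda_\mu(m)$. No condition is imposed at the points $p_k$.

We will use the following consequence of the interpolation inequalities on unit balls. If a section is $O(r^{-a})$ with $a>0$, and all its derivatives are bounded, then all its derivatives are $O(r^{-a'})$ for every $a'<a$. In particular, after decreasing $\epsilon$, all derivatives of $\beta$ are $O(r^{-1-\epsilon})$.

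\subsection{Analytic tools}
For two metrics, let $\delta(H,H')$ be the largest absolute value of an eigenvalue of $\log(H^{-1}H')$ on $V$. It is independent of the frame and satisfies the triangle inequality. We put $\Delta=\sum\partial_j^2$.

\begin{Lemma}\label{lem:tools}
The following hold on a mini-holomorphic bundle. The analogous statements hold for the Hermitian Yang--Mills equation on domains in $\CC^2$.
\begin{enumerate}
\item[(a)] We have $\Delta\,\delta(H,H')\ge-\|\cE(H)\|-\|\cE(H')\|$ as distributions. If $H$ is a solution and $v$ is a section of the bundle associated to $V$ or $V^*$ annihilated by $D_t$ and $D_{\bar z}$, then $\log|v|^2_H$ is subharmonic.
\item[(b)] On a compact domain with smooth boundary, there is a unique solution with given smooth boundary values.
\item[(c)] If $H$ is a solution in a holomorphic frame on a ball and $\delta(H,1)\le C$, then on any smaller ball each derivative of $H$ is bounded in terms of $C$.
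\end{enumerate}
\end{Lemma}

\begin{proof}
Take the product with a circle, with complex coordinate $t+it'$. Then $\cE(H)=0$ becomes the Hermitian Yang--Mills equation on a flat K\"ahler surface, and we may argue there.

Part (a) is standard; compare \cite[Lemma 3.1]{Si}. A holomorphic section satisfies $\Delta\log|v|^2\ge\langle\cE v,v\rangle/|v|^2$, with equality where $\nabla v=0$. At a given point, choose $v$ that maximizes $|v|_{H'}/|v|_H$ there and whose covariant derivative for $H$ vanishes there. Then $\log(|v|_{H'}^2/|v|_H^2)$ is a lower barrier for the top eigenvalue of $\log(H^{-1}H')$, and it satisfies the required inequality at that point. Now exchange $H$ and $H'$ and take the maximum.

For vector bundles, (b) is \cite[Theorem 1]{D3}. The solution is invariant under the circle by uniqueness. It is the limit of a heat flow that preserves reductions of the $G$-bundle, so it is a metric in our sense. Part (c) is the interior estimate of Bando and Siu \cite[Proposition 1]{BS}; see also \cite[Theorem C.1]{JW}.
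\end{proof}

A subharmonic function on the complement of $\Sigma$ that is bounded above by $O(|\log r_k|)$ near each $p_k$ still obeys the maximum principle. Indeed, one may subtract $\varepsilon\sum_k 1/r_k$ and let $\varepsilon\to0$.

For $S\in\oW^\lambda_\mu$, let $\cP_S$ be the mini-holomorphic bundle on $\RR^3\setminus\Sigma$ that has holomorphic frames $\sigma_\pm$ on $M_\pm$ with $\sigma_-=\sigma_+S$. We write $H_\pm$ for the matrices of a metric in these frames. Call $H$ \textbf{tame} if, near each $p_k$,
\[
\delta(H_\pm,1)=O(|\log r_k|)\qquad\text{on the half-space }\pm(t-t_k)\ge0.
\]
By \eqref{eq:lift}, a solution with Dirac singularities is tame. Lemma \ref{lem:tools}(a) and the maximum principle give the following.

\begin{Lemma}\label{lem:unique}
If $H,H'$ are tame solutions on $\cP_S$ and $\delta(H,H')\to0$ at infinity, then $H=H'$.
\end{Lemma}

\section{Main result}

\subsection{The scattering matrix}
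Fix a framed monopole. Outside a ball, we can write a section of its $G$-bundle as $\sigma=e_\pm\gamma\, d_\pm$, where $\gamma$ is a $G$-valued function. We say that $\sigma$ is \textbf{normalized at} $\pm\infty$ if $\gamma\to1$ as $t\to\pm\infty$, locally uniformly in $z$.

\begin{Lemma}\label{lem:ambiguity}
Let $\sigma$ be normalized at $\pm\infty$, and let $g(z)$ be a continuous $G$-valued function. Then $\sigma g$ is normalized at $\pm\infty$ if and only if $g$ takes values in $N^\pm$.
\end{Lemma}

\begin{proof}
We treat the upper sign. The condition is that $d_+gd_+^{-1}\to1$. By \eqref{eq:roots}, as $t\to+\infty$, conjugation by $d_+$ contracts $N^+$, fixes $L$, and expands $N^-$. This proves sufficiency. Conversely, the open cell $N^-LN^+$ is stable under conjugation by $T$. So $g$ lies in it, and each of its three factors tends to $1$ after conjugation. Hence the first two factors are trivial.
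\end{proof}

\begin{Proposition}\label{prop:scatter}
There is a unique pair of holomorphic frames $\sigma_\pm$ on $M_\pm$, normalized at $\pm\infty$, such that $\sigma_-=\sigma_+S$ with $S\in\W^\lambda_\mu$. They have the following properties.
\begin{enumerate}
\item[(a)] With $u_+$ as in \eqref{eq:gauss}, we have $\sigma_+u_+=e_+\gamma_0\,d_+$ for large $|z|$, where $\sup_t|\gamma_0-1|\to0$ as $z\to\infty$.
\item[(b)] If a sequence converges in $\oM^\lambda_\mu(m)$, then the matrices $S$ converge to the matrix of the limit.
\end{enumerate}
\end{Proposition}

We call $S$ the \textbf{scattering matrix}. By uniqueness, it depends only on the isomorphism class of the framed monopole.

\begin{proof}
Choose $R$ large enough that $\Sigma$ lies in $r<R$, and that on $r\ge R$ the framing is defined and $\alpha(\Phi^D)>0$ for all roots $\alpha$ of $\fn^+$. In the frame $e_+$, write
\[
D_t=\partial_t+\Phi^D+\beta_t,\qquad D_{\bar z}=\partial_{\bar z}+A^D_{\bar z}+\beta_{\bar z},
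\]
where $\beta_t$ and $\beta_{\bar z}$ are $\mathfrak g$-valued linear combinations of the components of $\beta$.

\emph{Step 1: the equation along vertical lines.}
Let $J$ be either a ray $\{z\}\times[R,\infty)$ with $z\in\CC$, or a line $\{z\}\times\RR$ with $|z|>R$. A section $\sigma=e_+\gamma\,d_+$ satisfies $D_t\sigma=0$ if and only if $\partial_t\gamma+[\Phi^D,\gamma]+\beta_t\gamma=0$. For small $\xi\in\mathfrak g$ and $\gamma=e^\xi$, this reads
\begin{equation}\label{eq:ode}
\partial_t\xi+[\Phi^D,\xi]=-\frac{\ad\xi}{e^{\ad\xi}-1}\,\beta_t .
\end{equation}
Define a right inverse $\cG$ of the operator on the left by variation of constants. We integrate the $\fn^+$-component from the lower end of $J$, and the $(\fl\oplus\fn^-)$-component from $+\infty$. On the root space of $\alpha$ the kernel is $\pm\exp(-\int_{t'}^t\alpha(\Phi^D))$, which has absolute value at most $1$ on the range of integration.

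For $\alpha$ a root of $\fn^\pm$, the integral of $\alpha(\Phi^D)$ diverges at each infinite end of $J$. By dominated convergence, $\cG$ therefore maps $L^1(J,\mathfrak g)$ to the Banach space $\mathcal C$ of continuous functions that tend to $0$ at $+\infty$ and, if $J$ is a line, to an element of $\fl$ at $-\infty$. The norm of $\cG$ is bounded independently of $J$.

By \eqref{eq:decay}, we have $\|\beta_t\|_{L^1(J)}=O(\operatorname{dist}(0,J)^{-\epsilon})$. After enlarging $R$, the contraction mapping theorem gives a solution $\xi\in\mathcal C$ of \eqref{eq:ode} with $\|\xi\|\le C\|\beta_t\|_{L^1(J)}$.

On both families of intervals, $A^D_{\bar z}$ and its derivatives are bounded. So all $z$- and $\bar z$-derivatives of $\beta_t$ are $O(r^{-1-\epsilon})$, and $\beta_t$ is a smooth function of $z$ with values in $L^1$. The $z$- and $\bar z$-derivatives of $\int_{t'}^tr^{-1}$ are bounded uniformly in $t$ and $t'$, so $\cG$ also depends smoothly on $z$. By the implicit function theorem, $\xi$ is a smooth function of $z$ with values in $\mathcal C$.

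We obtain a section $\tilde\sigma_+$ on $t\ge R$ from the rays, and a section $\sigma_0=e_+\gamma_0d_+$ on $|z|>R$ from the lines. Both are annihilated by $D_t$ and normalized at $+\infty$, and $\sup_t|\gamma_0-1|=O(|z|^{-\epsilon})$. Write $h(z)^{-1}\in L$ for the limit of $\gamma_0$ as $t\to-\infty$. The same construction on downward rays gives a section $\tilde\sigma_-$ on $t\le-R$, annihilated by $D_t$ and normalized at $-\infty$.

\emph{Step 2: holomorphicity.}
For $\sigma=\tilde\sigma_+$ or $\sigma_0$, write $D_{\bar z}\sigma=\sigma\chi$. The function $\chi$ is independent of $t$, because $D_t$ and $D_{\bar z}$ commute. We have
\begin{equation}\label{eq:chi}
d_+\chi\, d_+^{-1}=\gamma^{-1}\bigl(\partial_{\bar z}\gamma+[A^D_{\bar z},\gamma]+\beta_{\bar z}\gamma\bigr).
\end{equation}
The right side is bounded on $J$ and tends to $0$ as $t\to+\infty$. Hence $\chi\in\fn^+$. On a line, conjugation by $d_+$ expands $\fn^+$ as $t\to-\infty$, so $\chi=0$. Thus $\sigma_0$ is a holomorphic frame.

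Now let $t\to-\infty$ in \eqref{eq:chi}. Since $A^D_{\bar z}$ is bounded and central in $\fl$, we find that $h$ is holomorphic. It tends to $1$ as $z\to\infty$, so it is holomorphic at infinity. The holomorphic frame $\sigma_0z^\mu h$ is normalized at $-\infty$.

\emph{Step 3: removing the unipotent ambiguity.}
Since $\chi\in\fn^+$, the sections $\tilde\sigma_+n$ with $n\in N^+$ form a holomorphic principal $N^+$-bundle on $\CC$. By Lemma \ref{lem:ambiguity}, $\sigma_0$ is a holomorphic section of it over $|z|>R$. We use this section to extend the bundle to $\PP^1$.

The group $N^+$ is an iterated extension of vector groups, and $H^1(\PP^1,\mathcal O)=0$. So the extended bundle has a unique holomorphic section $\sigma_+$ that agrees with $\sigma_0$ at infinity. It is normalized at $+\infty$ by Lemma \ref{lem:ambiguity}. Moreover $\sigma_0=\sigma_+u_+$, where $u_+$ is $N^+$-valued and holomorphic near infinity, with $u_+(\infty)=1$. Transport by $D_t$ extends $\sigma_+$ to a holomorphic frame on $M_+$.

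In the same way, $\tilde\sigma_-$ and $\sigma_0z^\mu h$ give a holomorphic frame $\sigma_-$ on $M_-$, normalized at $-\infty$, with $\sigma_0z^\mu h=\sigma_-u_-^{-1}$. Therefore $\sigma_-=\sigma_+S$, where $S$ is holomorphic on $\CC\setminus\{z_k\}$ and equals $u_+z^\mu hu_-$ near infinity.

Near $p_k$, we have $\sigma_\pm=\tau_\pm g_\pm$, with $\tau_\pm$ as in \eqref{eq:lift} and $g_\pm$ holomorphic near $z_k$. So $S=g_+^{-1}(z-z_k)^{\lambda_k}g_-$. Thus $S$ is meromorphic on $\PP^1$, and it lies in $\W^\lambda_\mu$. Property (a) holds by Step 1.

\emph{Step 4: uniqueness and continuity.}
By Lemma \ref{lem:ambiguity}, any other pair is $\sigma_\pm n_\pm$ for entire functions $n_\pm\colon\CC\to N^\pm$. Its matrix has unipotent factors $n_+^{-1}u_+$ and $u_-n_-$. These must tend to $1$ at infinity, so $n_\pm=1$ by Liouville's theorem.

For a convergent sequence of monopoles, one $R$ works for all terms. By the uniform decay, $\beta_t$ and its $z$- and $\bar z$-derivatives converge in $L^1(J)$, locally uniformly in $z$. Hence the fixed points in Step 1 converge smoothly. The sections in Step 3 are obtained by solving finitely many inhomogeneous $\bar\partial$-equations on $\PP^1$ with solutions vanishing at infinity, so they converge too. Thus $u_\pm$ and $h$ converge on a large circle, which proves (b).
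\end{proof}

\subsection{A model at infinity}\label{sec:model}
Now let $S=u_+z^\mu hu_-\in\oW^\lambda_\mu$. Choose smooth functions $\theta_+,\theta_0,\theta_-$ of $t/r$, with values in $[0,1]$, such that
\begin{itemize}
\item $\theta_\pm=0$ for $\pm t/r\ge\frac34$, and $\theta_\pm=1$ for $\pm t/r\le\frac12$;
\item $\theta_0=0$ for $t/r\ge\frac14$, and $\theta_0=1$ for $t/r\le-\frac14$.
\end{itemize}
For $g$ near $1$, write $g^\theta=\exp(\theta\log g)$. For $R$ large, define a smooth isomorphism $\Gamma$ from the $G$-bundle of the Dirac monopole to $\cP_S$, over $r\ge R$, by
\begin{equation}\label{eq:Gamma}
\Gamma\sigma^D_+=\sigma_+u_+^{\theta_+}h^{\theta_0}\quad(t/r\ge-\tfrac12),\qquad
\Gamma\sigma^D_-=\sigma_-u_-^{-\theta_-}\quad(t/r\le-\tfrac14).
\end{equation}
The two formulas agree on the overlap, because $\sigma_+u_+hz^\mu=\sigma_-u_-^{-1}$. The factors $u_\pm$ and $h$ occur only where $|z|\ge r/2$, and there they are $1+O(r^{-1})$.

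Let $\hat H$ be the metric on $\cP_S$, over $r\ge R$, that makes $\Gamma$ an isometry. Let $\hat\beta$ be the difference between the operators $\Gamma^{-1}D_t\Gamma$, $\Gamma^{-1}D_{\bar z}\Gamma$ and those of the Dirac monopole.

\begin{Lemma}\label{lem:model}
We have $|\nabla^j\hat\beta|\le C_jr^{-2-j}$ and $\|\cE(\hat H)\|\le Cr^{-3}$. For a convergent sequence in $\oW^\lambda_\mu$, the radius $R$ and all the constants can be chosen uniformly, and $\Gamma$ and $\hat H$ converge in $C^\infty_{\rm loc}$.
\end{Lemma}

\begin{proof}
Put $g=u_+^{\theta_+}h^{\theta_0}$. In the frame $e_+$, the components of $\hat\beta$ are $d_+(g^{-1}\partial g)d_+^{-1}$, for $\partial=\partial_t$ and $\partial_{\bar z}$. They vanish except where a cutoff function varies. There the $j$-th derivatives of $g^{-1}\partial g$ are $O(r^{-2-j})$.

Where $\theta_0$ varies, $g^{-1}\partial g$ lies in $\fl$, which commutes with $d_+$ and $\Phi^D$. Where $\theta_+$ varies, $g^{-1}\partial g$ lies in $\fn^+$ and $t\ge r/2$. Conjugation by $d_+$ multiplies its $\alpha$-component by $e^{-\alpha(m)t}(r+t)^{-\alpha(\mu)/2}$. If $\alpha(m)>0$, this factor and its derivatives decay exponentially. Otherwise $\alpha(\mu)>0$, the $j$-th derivatives of the factor are $O(r^{-j})$, and $\alpha(\Phi^D)=O(r^{-1})$. The region where $\theta_-$ varies is symmetric.

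This proves the bounds on $\hat\beta$, and also that $[\Phi^D,\hat\beta]=O(r^{-3})$. The Dirac monopole is a solution. So $\cE(\hat H)$ is a sum of terms linear in $\nabla\hat\beta$ and $[\Phi^D,\hat\beta]$ and terms quadratic in $\hat\beta$, and it is $O(r^{-3})$. The last assertion follows from Lemma \ref{lem:factors}.
\end{proof}

The next lemma turns a bound on the metric into the boundary condition \eqref{eq:decay}. We use $\Gamma$ to identify the two bundles.

\begin{Lemma}\label{lem:asymptotics}
Let $H=\hat He^s$ be a solution on $r\ge R$, with $s$ self-adjoint, and suppose that $\delta(H,\hat H)\le Cr^{-1}\log r$. Then the unitary identification $\Gamma e^{-s/2}$ satisfies \eqref{eq:decay} with $\epsilon=3/10$. The constants depend only on $C$ and on those in Lemma \ref{lem:model}. For this framing, $\sigma_\pm$ is normalized at $\pm\infty$.
\end{Lemma}

\begin{proof}
Consider a unit ball far from the origin. Take the frame $\sigma_+$, $\sigma_+u_+$, or $\sigma_-$, according as its centre has $t/r\ge\frac12$, $|t/r|<\frac12$, or $t/r\le-\frac12$. Multiply it by the value at the centre of $d_+^{-1}$, $d_+^{-1}$, or $d_-^{-1}$, respectively. By \eqref{eq:Gamma}, this holomorphic frame differs from $\Gamma e_\pm$ by a matrix that is uniformly bounded, together with its inverse and all its derivatives.

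Lemma \ref{lem:tools}(c) now shows that all derivatives of $s$ are bounded. By interpolation, $s$ and all its derivatives are $O(r^{-9/10})$.

Let $\Delta_D=\sum\nabla_j^2$ be the Laplacian of $A^D$. The linearization of $\cE$ at the Dirac metric is
\[
4\nabla_{\bar z}\nabla_z+(\nabla_t+\ad\Phi^D)(\nabla_t-\ad\Phi^D)=\Delta_D-(\ad\Phi^D)^2,
\]
where the curvature terms cancel by \eqref{eq:bog}. The remaining terms of $\cE(H)$ are at least quadratic in the $2$-jet of $s$, or else contain the $1$-jet of $\hat\beta$. Hence
\begin{equation}\label{eq:linear}
\Delta_Ds-(\ad\Phi^D)^2s=O(r^{-9/5}).
\end{equation}

The operator in \eqref{eq:linear} preserves the root decomposition. If $\alpha(m)\ne0$, then Kato's inequality gives $\Delta|s_\alpha|\ge c|s_\alpha|-Cr^{-9/5}$ for large $r$, with $c>0$. Comparison with a multiple of $r^{-9/5}$ gives $s_\alpha=O(r^{-9/5})$. On the other components, $\ad\Phi^D=O(r^{-1})$. Therefore both $[\Phi^D,s]$ and $\Delta_Ds$ are $O(r^{-9/5})$.

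On the region $\pm t\ge-r/2$, the connection form of $A^D$ in the frame $e_\pm$ is $O(r^{-1})$, and its derivative is $O(r^{-2})$. So the ordinary Laplacian of $s$ in that frame is also $O(r^{-9/5})$. The gradient estimate for Poisson's equation on a ball of radius $r^{1/2}$ gives
\[
|\nabla s|\le C\bigl(r^{-1/2}r^{-9/10}+r^{1/2}r^{-9/5}\bigr)=O(r^{-13/10}).
\]

In the new framing, the operators $D_t$ and $D_{\bar z}$ are the conjugates by $e^{s/2}$ of the Dirac operators plus $\hat\beta$. Hence
\[
|\beta|\le C\bigl(|\hat\beta|+|\nabla s|+|[\Phi^D,s]|\bigr)=O(r^{-13/10}),
\]
and all derivatives of $\beta$ are bounded. Finally, $\Gamma\sigma_\pm^D=\sigma_\pm$ for $\pm t/r\ge\frac34$, and $s\to0$. So $\sigma_\pm$ is normalized.
\end{proof}

\subsection{Classification of monopoles}

\begin{Theorem}\label{thm:bijection}
The scattering matrix defines a bijection $\M^\lambda_\mu(m)\to\W^\lambda_\mu$.
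\end{Theorem}

\begin{proof}
Suppose that two framed monopoles have the same scattering matrix $S$. Their frames $\sigma_\pm$ identify both $G$-bundles with $\cP_S$. Let $g$ be the resulting isomorphism between them, viewed through the framings. It tends to $1$ as $t\to\pm\infty$, locally uniformly in $z$, because the frames are normalized. It also matches the frames $\sigma_+u_+$. So by Proposition \ref{prop:scatter}(a), it tends to $1$ as $z\to\infty$, uniformly in $t$.

Thus $g\to1$ at infinity, and the distance between the two solutions on $\cP_S$ tends to zero. They are equal by Lemma \ref{lem:unique}. Hence $g$ is an isomorphism of framed monopoles, and scattering is injective.

Now let $S\in\W^\lambda_\mu$. Near each $p_k$, a factorization $S=g_+^{-1}(z-z_k)^{\lambda_k}g_-$ gives holomorphic frames $\tau_\pm=\sigma_\pm g_\pm^{-1}$ of $\cP_S$. Extend the metric $\hat H$ of \S\ref{sec:model} smoothly to $\RR^3\setminus\Sigma$, so that near $p_k$ it equals the Dirac metric $(\ell_k^\pm)^{\mp\lambda_k}$ in these frames. This is possible because $G/K$ is contractible.

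Then $\|\cE(\hat H)\|\le C(1+r)^{-3}$ everywhere. Let $f$ be the solution of $\Delta f=-C(1+r)^{-3}$ on $\RR^3$ that vanishes at infinity. It is positive and bounded, and $f=O(r^{-1}\log r)$.

For large $j$, use Lemma \ref{lem:tools}(b) to find a solution $H^{(j)}$ on the domain
\[
\{r\le j,\ \ r_k\ge1/j\text{ for all }k\}
\]
that equals $\hat H$ on the boundary. By Lemma \ref{lem:tools}(a), the function $\delta(H^{(j)},\hat H)-f$ is subharmonic, so it is nonpositive. By Lemma \ref{lem:tools}(c), a subsequence converges in $C^\infty_{\rm loc}$ to a solution $H$ on $\RR^3\setminus\Sigma$ with
\begin{equation}\label{eq:close}
\delta(H,\hat H)\le f .
\end{equation}

We check the behaviour at $p_k$ by the removable singularity argument of \cite{MY}. In the frame \eqref{eq:lift}, the metric $\hat H$ is the identity matrix. By \eqref{eq:hym} and \eqref{eq:close}, $H$ is a bounded Hermitian Yang--Mills metric on a punctured ball in $\CC^2$. Let $H'$ be the smooth Hermitian Yang--Mills metric on the whole ball with the same boundary values. Then $\delta(H,H')$ is bounded, subharmonic away from the centre, and zero on the boundary. So it vanishes, and $H$ has a Dirac singularity of charge $\lambda_k$.

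By \eqref{eq:close} and Lemma \ref{lem:asymptotics}, $H$ defines a framed monopole for which the frames $\sigma_\pm$ are normalized. Its scattering matrix is $S$, by the uniqueness in Proposition \ref{prop:scatter}.
\end{proof}

\subsection{Bubbling}

\begin{Theorem}\label{thm:bubbling}
A sequence converges in $\oM^\lambda_\mu(m)$ if and only if its scattering matrices converge in $\oW^\lambda_\mu$, and then the limits correspond. Thus scattering is a homeomorphism $\oM^\lambda_\mu(m)\to\oW^\lambda_\mu$.
\end{Theorem}

\begin{proof}
One direction is Proposition \ref{prop:scatter}(b). For the other, let $S_n\to S$. Let $H_n$ and $H$ be the solutions on $\cP_{S_n}$ and $\cP_S$ constructed in Theorem \ref{thm:bijection}. Let $\hat H_n$ and $\hat H$ be the models of \S\ref{sec:model}, defined on a common region $r\ge R$ that lies outside a ball about the origin containing $\Sigma$. Put
\[
\delta_n=\delta(H_n,\hat H_n),\qquad c_n=\sup_{r=2R}\delta_n .
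\]
Each $\delta_n$ tends to zero at infinity. Our task is to bound $c_n$. Below, $C$ denotes constants independent of $n$.

\emph{The interior estimate.}
Let $v\in V$ be a unit vector. Put $v'=\prod_k(z-z_k)^q\,S_n^{-1}v$. This is a polynomial in $z$, of bounded degree and with bounded coefficients. Since $\ell_k^+\ell_k^-=|z-z_k|^2$, the two expressions
\begin{equation}\label{eq:psi}
\psi=\log(v^*H_{n,+}v)+q\sum_k\log\ell_k^+,\qquad
\psi=\log(v'^*H_{n,-}v')-q\sum_k\log\ell_k^-
\end{equation}
agree on $M_+\cap M_-$. The first is subharmonic on $M_+$ and the second on $M_-$, by Lemma \ref{lem:tools}(a) and the harmonicity of $\log\ell_k^\pm$. So they define a subharmonic function $\psi$ on $\RR^3\setminus\Sigma$.

Since $H_n$ is tame, $\psi$ is bounded above by a multiple of $|\log r_k|$ near $p_k$. The multiple may depend on $n$, but this does not affect the maximum principle. On the sphere $r=2R$ we have $\psi\le c_n+C$. This follows by using the first expression in \eqref{eq:psi} on the upper hemisphere and the second on the lower, where $\hat H_{n,+}$ and $\hat H_{n,-}$ are respectively bounded. Therefore $\psi\le c_n+C$ on the whole ball $r\le2R$.

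This is an upper bound for $H_{n,+}$. The same argument applies to $V^*$, giving a lower bound, and also with the two signs exchanged. We conclude that
\begin{equation}\label{eq:interior}
\delta(H_{n,\pm},1)\le c_n+C+q\sum_k|\log\ell_k^\pm|\qquad\text{on }M_\pm\cap\{r\le2R\}.
\end{equation}
In particular, $\delta_n\le c_n+C$ on the smaller sphere $r=R$. It is essential that $c_n$ occurs here with coefficient one.

\emph{The exterior estimate.}
On $r>R$ we have $\Delta\delta_n\ge-C(1+r)^{-3}$, by Lemmas \ref{lem:tools}(a) and \ref{lem:model}. Let $f$ be as in the proof of Theorem \ref{thm:bijection}, for this constant $C$. The maximum principle gives
\begin{equation}\label{eq:exterior}
\delta_n\le(c_n+C)\,\frac Rr+f\qquad(r\ge R).
\end{equation}
Setting $r=2R$, we obtain $c_n\le\frac12c_n+C$. So the sequence $c_n$ is bounded.

\emph{Passing to the limit.}
By \eqref{eq:interior} and \eqref{eq:exterior}, the matrices $H_{n,\pm}$ and their inverses are locally uniformly bounded on $M_\pm$. By Lemma \ref{lem:tools}(c), every subsequence has a further subsequence that converges in $C^\infty_{\rm loc}$ to a solution $H'$ on $\cP_S$. This solution is tame by \eqref{eq:interior}, and $\delta(H',\hat H)\to0$ at infinity by \eqref{eq:exterior}. Lemma \ref{lem:unique} gives $H'=H$. Hence $H_{n,\pm}\to H_\pm$ in $C^\infty_{\rm loc}$.

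It follows that the transition functions, the framings, and the pairs $(A,\Phi)$ converge in the unitary frames $\sigma_\pm H_{n,\pm}^{-1/2}$. By \eqref{eq:exterior} and Lemma \ref{lem:asymptotics}, the constants in \eqref{eq:decay} are uniform. This is convergence in $\oM^\lambda_\mu(m)$.
\end{proof}

\subsection{Concluding remarks}

\subsubsection{Existence of singular monopoles}
For regular masses, the following criterion was conjectured in \cite{MRV}.

\begin{Corollary}\label{cor:exist}
The space $\M^\lambda_\mu(m)$ is nonempty if and only if $\mu\le\sum_k\lambda_k$.
\end{Corollary}

\begin{proof}
By Theorem \ref{thm:bijection}, we must decide when $\W^\lambda_\mu$ is nonempty. Suppose that it contains $S$. Comparing the homotopy classes of $S$ on a large circle and on small circles about the $z_k$ shows that $\sum\lambda_k-\mu$ lies in the coroot lattice. Let $\Lambda$ be a dominant weight, and consider the diagonal matrix coefficient of $S$ at a lowest weight vector of weight $-\Lambda$. It has a pole of order at most $\langle\lambda_k,\Lambda\rangle$ at $z_k$, and it is asymptotic to $z^{-\langle\mu,\Lambda\rangle}$ at infinity. So $\langle\sum\lambda_k-\mu,\Lambda\rangle\ge0$ for all such $\Lambda$, as required.

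For the converse we use the multiplication of slices from \cite[\S 2(vi)]{BFN}. The Gauss decomposition of $G_1[[z^{-1}]]$ shows that
\[
\W_{\mu_1}\W_{\mu_2}\subset U^+((z^{-1}))\,z^{\mu_1+\mu_2}\,T_1[[z^{-1}]]\,U^-((z^{-1})).
\]
An element of the right side can be moved into $\W_{\mu_1+\mu_2}$ by $U^+[z]\times U^-[z]$ \cite[\S 3.1]{MW}, and this does not change its singularities. Now $(z-z_k)^{\lambda_k}$ lies in $\W_{\lambda_k}$. For a simple coroot $\alpha^\vee$, the image of $\left(\begin{smallmatrix}0&1\\-1&z\end{smallmatrix}\right)$ under the corresponding map $SL_2\to G$ lies in $\W_{-\alpha^\vee}\cap G[z]$. Multiplying such elements successively gives a point of $\W^\lambda_\mu$.
\end{proof}

\subsubsection{The boundary condition}
For general $m$, the rate of decay in \eqref{eq:decay} is part of the definition of the moduli space. For regular $m$ it is automatic, by an argument that goes back to Jaffe and Taubes \cite{JT} for $SU(2)$.

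\begin{Proposition}
Let $m$ be regular and dominant. Suppose that a monopole on the complement of a ball satisfies $|F_A|\to0$, and that the conjugacy class of $\Phi$ tends to that of $m$. Then it has a framing satisfying \eqref{eq:decay}, for some $\mu\in P$.
\end{Proposition}

\begin{proof}
Put $\Psi=\nabla\Phi$ and $\eta=[\Phi,\Psi]$. By Uhlenbeck's gauge fixing and elliptic regularity on unit balls, all derivatives of $\Psi$ tend to zero. Far from the origin, $\Phi$ is regular. It reduces $E$ to $T\cap K$, so that $\Phi$ becomes a function with values in the dominant chamber. Write $A=A^0+a$, where $A^0$ is a connection on this reduction and $a$ is orthogonal to $\ft$. Then $\eta=-(\ad\Phi)^2a$.

Write $\Delta_A=\sum\nabla_j^2$. Equation \eqref{eq:bog} gives $\Delta_A\Phi=0$, and shows that $\Delta_A\Psi-(\ad\Phi)^2\Psi$ is a linear combination of the brackets $[\Psi_j,\Psi_l]$. Let $\perp$ denote the component orthogonal to $\ft$. Since $\ft$ is abelian,
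\[
|[X,Y]|\le C\bigl(|X^\perp||Y|+|X||Y^\perp|\bigr).
\]
We also have $|\Psi^\perp|\le C|\eta|$ and $|(\nabla\Psi)^\perp|\le C(|\eta|+|\nabla\eta|)$. The Leibniz rule now gives
\[
|\Delta_A\eta-(\ad\Phi)^2\eta|\le o(1)\,(|\eta|+|\nabla\eta|).
\]
Hence $\Delta|\eta|^2\ge c|\eta|^2$ for large $r$, with $c>0$. So $\eta$ and $a$ decay exponentially, and by interpolation so do their derivatives.

The $\ft$-component of \eqref{eq:bog} then says that $F_{A^0}=i*d\Phi$, up to terms that decay exponentially with all derivatives. Applying $d$, we see that $\Delta\Phi$ decays in the same way. So $\Phi=m+\mu/2r+O(r^{-2})$ for some $\mu\in P\otimes\RR$, and this expansion may be differentiated.

Integrating $F_{A^0}$ over large spheres shows that $\mu\in P$. The closed form $F_{A^0}-F_{A^D}$ is $O(r^{-3})$, so radial integration from infinity gives it a primitive $b=O(r^{-2})$ with bounded derivatives. The connections $A^0-b$ and $A^D$ have the same curvature on the simply connected complement of a ball. They are therefore gauge equivalent, and this equivalence is the framing.
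\end{proof}

\subsubsection{The hyper-K\"ahler metric}
Theorem \ref{thm:intro} transports the holomorphic symplectic structure of \cite{MW} to $\M^\lambda_\mu(m)$. It should be one of the holomorphic symplectic structures of the hyper-K\"ahler $L^2$-metric on the moduli space. We do not construct that metric here. The identification we have proved is a homeomorphism that respects the strata.

\end{document}
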